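\documentclass[twoside]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\numberwithin{thm}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Bad}{\mathrm{Bad}}

\begin{document}

\title{Glauber dynamics on the solutions of random regular $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Glauber dynamics on the solutions of a random $k$-SAT formula is predicted to equilibrate quickly at all densities below the clustering threshold. Recent algorithms sample solutions up to that threshold. Whether the single-site chain on a fixed formula mixes at exponentially large densities has remained open, in part because variables can be frozen by their neighbors.

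We prove that it does mix for random regular $k$-SAT at clause densities up to a constant multiple of $2^k/k$. This is a factor of order $k$ beyond the local lemma bound and within a factor $O(\log k)$ of the predicted threshold. The chain satisfies a weak Poincar\'e inequality with an absolute constant. It mixes in $O(n\log n)$ steps from a polynomially warm start, and in $O(n^3)$ steps from almost every solution.
\end{abstract}

\section{Introduction}

The simplest local walk on the solutions of a Boolean formula picks a variable at random and resamples it if both of its values are allowed. For random $k$-SAT, this Glauber dynamics is predicted to equilibrate quickly up to clause density $(1+o_k(1))2^k\log k/k$, where the solutions shatter into clusters \cite{KMRSZ,MS,ACO}. Wang, Yin, Yu and Zhang \cite{WYYZb} recently showed that Glauber updates can sample up to this density if the clauses are inserted one at a time during the run. We study the chain on a fixed formula.

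We work in the regular model, in which each of the $n$ variables occurs $d$ times positively and $d$ times negatively. The clause density is $2d/k$. Let $\mu_\Phi$ be the uniform measure on the solutions of $\Phi$, and let $P$ be the transition matrix of the dynamics.

\begin{thm}\label{thm:main}
There are absolute constants $c>0$ and $k_0$ such that for fixed $k\ge k_0$ and $2\le d\le c2^k$, the random regular $k$-SAT formula $\Phi$ has the following properties with probability tending to $1$ as $n\to\infty$.
\begin{enumerate}
\item For all but an $n^{-10}$ fraction of the solutions $\sigma$, and all $t\ge512n^3$, we have $d_{\mathrm{TV}}(P^t(\sigma,\cdot),\mu_\Phi)\le n^{-10}$.
\item For every initial law $\nu\le n^{10}\mu_\Phi$ and all $t\ge60n\log n$, we have $d_{\mathrm{TV}}(\nu P^t,\mu_\Phi)\le n^{-5}$.
\end{enumerate}
\end{thm}

The local lemma guarantees a solution only for $d=O(2^k/k)$, so the theorem holds well outside the local lemma regime. It does not prove the whole prediction: a factor of order $\log k$ in the density remains. We also do not treat worst-case initial solutions or the model with Poisson degrees.

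\subsection{Previous work}

Most work on sampling solutions of $k$-SAT avoids the single-site chain, since its state space can be disconnected. In the local lemma regime, Moitra \cite{Moitra} used linear programming, and Feng, Guo, Yin and Zhang \cite{FGYZ} used a chain on a projection of the solution space. For random formulas, Galanis, Goldberg, Guo and Yang \cite{GGGY} were the first to reach densities exponential in $k$. Chen, Lonkar, Wang, Yang and Yin \cite{CLWYY} reached $2^k/\mathrm{poly}(k)$; see also \cite{HLY}.

In the model with independent clauses, sampling is now possible up to the reconstruction threshold \cite{WYYZb,Rec}, and two typical solutions are joined by a short path of single flips \cite{WYYZa}. These results hold at higher densities than ours, but they answer different questions. Tracking equilibrium after the insertion of a random clause concerns the relaxation of one particular perturbation. Connectivity does not exclude bottlenecks. Mixing on a fixed formula requires that there be no slow mode at all.

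Rapid mixing of the single-site chain is known for monotone formulas, whose solution space is always connected. Hermon, Sly and Zhang \cite{HSZ} proved it for degree $O(2^{k/2})$ in general, and for degree $O(2^k/k)$ on random regular hypergraphs. We know of no earlier paper that bounds the mixing time of this chain on non-monotone random formulas at densities exponential in $k$.

Our proof draws on two existing methods. The first is the Bochner method for jump processes of Boudou, Caputo, Dai Pra and Posta \cite{BCDP}. It has recently been applied to the hard-core model \cite{GJMPPS}, and to colorings by splitting the squared generator into local pieces \cite{CL}. The second comes from the analysis of dynamics on trees. Martinelli, Sinclair and Weitz \cite{MSW} derived functional inequalities from strong concentration of the root marginal. Sly and Zhang \cite{SZ} extended this to hard constraints, obtaining the concentration from the tree recursion and conditioning on the effect of the rare frozen regions. We use a form of that scheme in which the frozen regions are pinned adaptively.

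\subsection{A weak Poincar\'e inequality}

Theorem \ref{thm:main} follows from a weak Poincar\'e inequality, in the sense of \cite{RW}; see \cite{HMRW} for the use of such inequalities in spin glasses. Write $\cE_\Phi(f)=n\langle f,(I-P)f\rangle_{\mu_\Phi}$ for the Dirichlet form of the chain in which each variable is updated at rate one.

\begin{thm}\label{thm:wpi}
Under the assumptions of Theorem \ref{thm:main}, with probability tending to $1$, every function $f$ from the solutions of $\Phi$ to $[0,1]$ satisfies
\[ \Var_{\mu_\Phi}(f)\le2\,\cE_\Phi(f)+n^{-30}. \]
\end{thm}

For the empty formula the optimal constant is $1$. Thus, up to the error term, the clauses slow the chain by at most a factor $2$.

\section{Preliminaries}

\subsection{The model}

Assume that $k$ divides $2dn$ and put $m=2dn/k$. There are clauses $C_1,\dots,C_m$ with $k$ \emph{slots} each. Each variable has $d$ positive and $d$ negative \emph{occurrences}, and $\Phi$ is a uniformly random bijection between slots and occurrences. Its \emph{factor graph} is the bipartite multigraph on variables and clauses with one edge per slot. The \emph{ball of radius $r$} around a variable $v$ is the subgraph formed by the clauses that contain a variable fewer than $r$ clause-steps from $v$, together with their variables.

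We write w.h.p.\ for ``with probability tending to $1$ as $n\to\infty$'', and assume throughout that $n$ is large. In bounds involving $n$, implied constants may depend on $k$ and $d$. We need one result on the model.

\begin{thm*}[Coja-Oghlan and Wormald \cite{COW}]
Let $k$ be large and $2d/k\le2^k\log2-\frac k2\log2-4$. Then the number of solutions of $\Phi$, divided by its expectation, converges in distribution to an almost surely positive random variable.
\end{thm*}

\subsection{Glauber dynamics}

A \emph{system} consists of a set $V$ of Boolean variables, a product measure $\rho=\bigotimes_v\rho_v$ on $\{0,1\}^V$ with full support, and a set of clauses. Let $\Omega$ be its set of solutions and $\mu=\rho(\cdot\mid\Omega)$. Put
\[ Q_vf=f-\mu(f\mid\sigma_{V\setminus v}),\qquad L=\sum_vQ_v,\qquad\cE(f)=\langle f,Lf\rangle=\sum_v\|Q_vf\|^2, \]
with norms in $L^2(\mu)$. The Glauber dynamics has transition matrix $I-L/|V|$. A variable is \emph{free} in $\sigma\in\Omega$ if flipping it gives another solution.

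Let $\Omega^v$ be the set of assignments of $V\setminus v$ for which both values of $v$ give solutions. Let $\mu^v=\rho(\cdot\mid\Omega^v)$, and let $\cE^v$ be the Dirichlet form of the Glauber dynamics for $\mu^v$. On $\Omega^v$, let $\partial_vf$ be the value of $f$ with $v=1$ minus its value with $v=0$. Set $s_v=\rho_v(0)\rho_v(1)$ and $\kappa_v=s_v\rho(\Omega^v)/\rho(\Omega)$. Then
\begin{equation}\label{eq:kappa}
\|Q_vf\|^2=\kappa_v\,\mu^v\big((\partial_vf)^2\big),\qquad\kappa_v\,\mu^v(A)\le\mu(\sigma_{V\setminus v}\in A).
\end{equation}
Variables with $\Omega^v=\varnothing$ contribute nothing below and are ignored.

\subsection{Partial formulas}\label{sub:partial}

As in \cite{COW}, let $q\in(0,\frac12)$ solve $2q=1-(1-q)^k$. Put
\[ \bar\pi=(1-q)^{k-1},\qquad\lambda=\frac q{1-q}=1-\bar\pi. \]
Then $q=\frac12-O(2^{-k})$ and $\bar\pi\le2^{2-k}$. For $b\in\{0,1\}^k$ with $|b|$ ones, let $\varphi(b)=\lambda^{|b|}\one\{b\ne0\}/\bar\varphi$, where $\bar\varphi=1+o_k(1)$ makes $\varphi$ a density with respect to $k$ fair bits. It is the density of $k$ Bernoulli$(q)$ bits conditioned not to be all zero. By the choice of $q$, each bit is fair under this law. Hence \emph{$\varphi$ has mean $1$ conditionally on any one bit}.

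For $\sigma\in\{0,1\}^n$, let $b_i(\sigma)$ be the truth values of the literals of $C_i$, and define
\[ w_t(\sigma)=\prod_{i\le t}\varphi(b_i(\sigma)),\qquad Z_t=2^{-n}\sum_\sigma w_t(\sigma),\qquad N=km+1. \]
Every assignment makes exactly $dn$ occurrences true, so $w_m$ is constant on the solutions of $\Phi$.

\begin{lem}\label{lem:first}
For every $\sigma$, $t$ and $I\subset[m]$,
\[ \E\big[w_t(\sigma)\mid(C_i)_{i\in I}\big]\le N\prod_{i\in I,\,i\le t}\varphi(b_i(\sigma)). \]
\end{lem}
\begin{proof}
Given these clauses, the truth values in the $M$ remaining slots are fair bits conditioned on their sum $S$ taking a known value $j$. So the remaining factors of $w_t$ have conditional expectation $\hat\Pr(S=j)/\Pr(S=j)$. Here $\Pr$ is the fair law, and under $\hat\Pr$ each remaining clause of index at most $t$ is independently given density $\varphi$.

For one such clause, $\hat\E x^{|b|}=[(1-q+qx)^k-(1-q)^k]/2q$. Since $1-2q=(1-q)^k$, the derivative of $\hat\E x^{|b|}/(1+x)^k$ has the sign of $1-(1-q+qx)^{k-1}$. This ratio is therefore largest at $x=1$. It follows that $\hat\E x^S\le(\frac{1+x}2)^M$ for all $x>0$. With $H$ the binary entropy function,
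\[ \hat\Pr(S=j)\le\inf_{x>0}x^{-j}\Big(\frac{1+x}2\Big)^M=2^{-M}e^{MH(j/M)}\le(M+1)\Pr(S=j).\qedhere \]
\end{proof}

Set $R=\lfloor(\log_2n)/10k\rfloor$. Call $\Phi$ \emph{tangle-free} if every ball of radius $R+2$ contains at most one cycle.

\begin{lem}\label{lem:whp}
W.h.p.\ $\Phi$ is tangle-free, $Z_m\ge1/n$, and $n^{-4}\le Z_t\le n^3$ for all $t$.
\end{lem}
\begin{proof}
A ball of radius $R+2$ has $s=O(n^{1/8})$ slots. As it is explored, each slot closes a cycle with conditional probability $O(s/n)$. So some ball has two cycles with probability $O(n\cdot s^4/n^2)=o(1)$.

In the notation of the previous proof, $\E Z_m=\hat\Pr(S=dn)/\Pr(S=dn)$. This is of order $1$ by the local limit theorem, because $S$ has mean $dn$ under both laws. The theorem of Coja-Oghlan and Wormald now gives $Z_m\ge1/n$ w.h.p. By Lemma \ref{lem:first} and Markov's inequality,
\[ \Pr(Z_t>n^3)\le Nn^{-3},\qquad\Pr(Z_t<n^{-4},\,Z_m\ge1/n)\le Nn^{-3}. \]
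Sum these bounds over $t\le m$.
\end{proof}

We consider two families of systems, and call $t$ the \emph{index} of each.
\begin{enumerate}
\item For $0\le t\le m$, the system $\cS_t$ has clauses $C_1,\dots,C_t$ and measure proportional to $w_t$. In particular $\cS_m$ has measure $\mu_\Phi$.
\item For $0\le t<m$ and $0<\eta\le1$, the system $\cS_{t,\eta}$ has one extra variable $y$ and the clauses $C_1,\dots,C_t$ and $C^*=C_{t+1}\vee y$. A solution $(\sigma,y)$ has weight $w_t(\sigma)\lambda^{|b_{t+1}(\sigma)|}\eta^y$.
\end{enumerate}
In both cases $\rho$ gives a factor $\lambda$ to each true occurrence of an original variable in a clause of the system. Since $\lambda^d\ge1-4c$, we have $\rho_v(1)\in[\frac13,\frac23]$ for $v\ne y$. The marginal weight of $\sigma$ in $\cS_{t,\eta}$ is
\begin{equation}\label{eq:soft}
w_{t,\eta}(\sigma)=w_t(\sigma)\lambda^{|b_{t+1}(\sigma)|}\big(\eta+\one\{b_{t+1}(\sigma)\ne0\}\big),\qquad\text{and}\qquad\tfrac12w_{t+1}\le w_{t,\eta}\le2w_t.
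\end{equation}

\subsection{Branches and pinning}\label{sub:pin}

Let $e$ be an occurrence of a variable $z$. The \emph{branch} $T_e$ consists of $z$, the clauses containing its other occurrences, the other variables of those clauses, and so on for $R$ generations of variables below $z$. Suppose that $T_e$ is a tree, meaning that no variable is met twice. Let $T_{e,t}$ be the component of $z$ after the clauses of index greater than $t$ are deleted.

Each variable $u$ of $T_{e,t}$ has a \emph{parent literal}, namely its literal in the clause above it; for $z$ this is $e$. The \emph{cavity measure} $\mu_u$ is defined on assignments of $u$ and its descendants. It is proportional to the product of $\varphi$ over the clauses below $u$, times $\lambda$ if the parent literal is true. Since $\varphi$ has conditional mean $1$, the parent literal is false with probability $1-q$ under $\mu_u$.

Fix a small absolute constant $a\le0.01$, to be chosen in Lemma \ref{lem:tensor}. We assume that $c$ is so small that $2d\bar\pi\le a/2$. Given a satisfying assignment of $T_{e,t}$, we process its variables from the bottom up and give each a number $x_u\in[0,1]$.
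\begin{enumerate}
\item Variables of generation $R$ are \emph{pinned}.
\item For any other $u$ and each clause $C$ directly below $u$, let $\pi_C=\prod x_{u'}$, the product being over the children $u'$ of $u$ in $C$. If $\sum_C\pi_C>a$, then $u$ is pinned.
\item Pinning $u$ \emph{reveals} the values of $u$ and all its descendants. We then set $x_u=1$ if the parent literal is false, and $x_u=0$ otherwise.
\item If $u$ is not pinned, we define $x_u$ by
\begin{equation}\label{eq:bp}
\frac{x_u}{1-x_u}=\frac{1-q}q\prod_C\Big(\frac{1-\pi_C}{1-\bar\pi}\Big)^{\varepsilon_C}.
\end{equation}
Here $\varepsilon_C=1$ if the literal of $u$ in $C$ has the sign of its parent literal, and $\varepsilon_C=-1$ otherwise.
\end{enumerate}

The procedure reads only revealed values. So conditioning on its outcome is the same as conditioning on the values of the revealed variables. Let $\hat\mu_u$ be $\mu_u$ conditioned on the outcome of the procedure up to and including $u$. Equation \eqref{eq:bp} is the usual tree recursion, so $x_u$ is the $\hat\mu_u$-probability that the parent literal is false. Consequently
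\[ \delta_u=\frac{x_u}{1-q}-1\in[-1,1] \]
has mean zero under $\mu_u$. If $u$ is not pinned, the logarithm of the product in \eqref{eq:bp} is at most $3a$ in absolute value, so $x_u\in[\frac13,\frac23]$.

Let $\Bad_{e,t}$ be the set of $\sigma$ satisfying $C_1,\dots,C_t$ for which $|\delta_z|>1/k$. It contains every such $\sigma$ for which $z$ is pinned. If $T_e$ is not a tree, put $\Bad_{e,t}=\varnothing$.

\subsection{Outline of the proof}

We first show that the pinning procedure rarely reaches the top of a branch, and that it then has little effect there.

\begin{thm}\label{thm:conc}
W.h.p., $\ \sum_{e,t}2^{-n}\sum_{\sigma\in\Bad_{e,t}}w_t(\sigma)\le n^{-96}$.
\end{thm}

Next we compute $\|Lf\|^2$ one clause at a time. Call a clause of a system \emph{exceptional} if it is $C^*$, contains a variable twice, or shares two variables with another clause. Call it \emph{ordinary} otherwise. For $z$ in an ordinary clause $C$, let $\psi_{z,C}(\sigma)$ be the probability that the literal of $z$ in $C$ is false after $z$ is resampled subject to all clauses except $C$. This depends only on variables outside $C$. For an absolute constant $B\ge1$, given by Lemma \ref{lem:cube}, define on $\Omega^v$
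\[ W_v=B\sum_{\substack{C\ni v\\ \text{ordinary}}}\ \prod_{z\in C\setminus v}\psi_{z,C}+\sum_{\substack{C\ni v\\ \text{exceptional}}}\one\{\text{at most one variable other than $v$ satisfies $C$}\}. \]

\begin{thm}\label{thm:bochner}
In each of the systems $\cS_t$ and $\cS_{t,\eta}$, every function $f$ satisfies
\[ \|Lf\|^2\ge\sum_v\kappa_v\Big[\mu^v\big((\partial_vf)^2\big)+\tfrac12\cE^v(\partial_vf)-\mu^v\big(W_v(\partial_vf)^2\big)\Big]. \]
\end{thm}

The typical size of $W_v$ is of order $d2^{-k}$, which explains the range of Theorem \ref{thm:main}. Bounding the interacting pairs of variables one by one would give $kd2^{-k}$ instead. However, $W_v$ can be of order $d$ when many neighbors of $v$ are frozen. These states are paid for by the term $\cE^v$, through the following Hardy-type inequality.

\begin{lem}\label{lem:hardy}
Let $\Phi$ be tangle-free, and let $v$ be a variable of a system of index $t$. There is an event $G_v$, not depending on the value of $v$, whose complement is contained in $\bigcup_e\Bad_{e,t}$, such that for all $g$,
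\[ \mu^v(\one_{G_v}W_vg^2)\le\tfrac12\mu^v(g^2)+\tfrac12\cE^v(g). \]
\end{lem}

\begin{cor}\label{cor:decay}
W.h.p., in all the systems $\cS_t$ and $\cS_{t,\eta}$, every $f$ with values in $[0,1]$ satisfies
\[ \cE(e^{-sL}f)\le e^{-s}\cE(f)+2n^{-90}\qquad\text{for all }s\ge0. \]
\end{cor}
\begin{proof}
By Theorem \ref{thm:conc}, Lemma \ref{lem:whp} and \eqref{eq:soft}, we have $\mu(G_v^c)\le4n^{-92}$. Also $W_v=O(1)$ and $|\partial_vf|\le1$. So Theorem \ref{thm:bochner}, Lemma \ref{lem:hardy} and \eqref{eq:kappa} give $\|Lf\|^2\ge\frac12\cE(f)-n^{-90}$. Apply this to $f_s=e^{-sL}f$, which takes values in $[0,1]$, and use $\frac d{ds}\cE(f_s)=-2\|Lf_s\|^2$.
\end{proof}

Corollary \ref{cor:decay} excludes relaxation on intermediate time scales, but it still allows several well separated clusters. We rule these out by following the main cluster as the clauses are added. For a probability measure $\nu$ on $\{0,1\}^n$ and a set $S$, put
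\[ \partial_\nu S=\sum\min\{\nu(\sigma),\nu(\sigma')\}, \]
where the sum is over $\sigma\in S$ and $\sigma'\notin S$ at Hamming distance one.

\begin{thm}\label{thm:iso}
There is an absolute constant $K$ such that w.h.p., every set $S$ satisfies
\[ \min\{\mu_\Phi(S),\mu_\Phi(S^c)\}\le K\log n\cdot\partial_{\mu_\Phi}S+2n^{-38}. \]
\end{thm}

Theorem \ref{thm:conc} is proved in Section \ref{sec:conc}, Lemma \ref{lem:hardy} in Section \ref{sec:hardy}, Theorem \ref{thm:bochner} in Section \ref{sec:bochner} and Theorem \ref{thm:iso} in Section \ref{sec:iso}. Section \ref{sec:mix} deduces the main theorems. The constants $a$ and $B$ are fixed first, then $c$, and finally $k_0$.

\section{Concentration of the tree recursion}\label{sec:conc}

Fix $p=3000$, and consider a branch $T_{e,t}$ with $T_e$ a tree.

\begin{lem}\label{lem:moment}
If $c$ is small and $k$ is large, then every variable $u$ of generation $R-h$, $h\ge1$, satisfies
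\[ \mu_u(\delta_u^p)\le(2^{1/12}-1)^p\,2^{-kp(h-1)/3}. \]
\end{lem}
\begin{proof}
Let $\E_0$ be expectation when the subtrees of the children of $u$ are independent and follow their cavity measures. Their law under $\mu_u$ is obtained by adding an independent value for $u$ and conditioning on the clauses directly below $u$. The conditioning event has probability at least $1-2d\bar\pi\ge\frac12$. So this law has density at most $2$ with respect to $\E_0$. Under $\E_0$ the variables $Y_C=\pi_C-\bar\pi$ are independent and centered.

If $u$ is pinned, then $\sum Y_C\ge a/2$, so $|\delta_u|\le\frac2a|\sum Y_C|$. If not, then $\sum|Y_C|\le1$. Expanding the logarithm of \eqref{eq:bp} then bounds $|\delta_u|$ by an absolute constant times $|\sum\varepsilon_CY_C|+\sum Y_C^2$, and $\sum Y_C^2\le(\sum Y_C^2)^{1/2}$. In all cases,
\[ |\delta_u|\le K_1\Big(\Big|\sum Y_C\Big|+\Big|\sum\varepsilon_CY_C\Big|+\Big(\sum Y_C^2\Big)^{1/2}\Big) \]
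with $K_1$ depending only on $a$. The Marcinkiewicz--Zygmund and Rosenthal inequalities give a constant $K_2$, depending only on $a$ and $p$, such that
\begin{equation}\label{eq:ros}
\mu_u(\delta_u^p)\le K_2\Big[\Big(\sum_C\E_0Y_C^2\Big)^{p/2}+\sum_C\E_0Y_C^p\Big].
\end{equation}

When $h=1$, each $\pi_C$ is a Bernoulli$(\bar\pi)$ variable. The right side of \eqref{eq:ros} is then at most a constant times $d\bar\pi\le4c$, which proves the claim for small $c$.

For $h>1$, let $M$ be the bound for the children, so that $\|1+\delta_{u'}\|_p\le1+M^{1/p}\le2^{1/12}$. Number the children in $C$ by $1,\dots,k-1$. Then $Y_C=\bar\pi\sum_i\delta_i\prod_{j<i}(1+\delta_j)$, and independence gives
\[ \|Y_C\|_p\le\bar\pi k2^{k/12}M^{1/p}. \]
There are at most $2d\le2^k$ clauses. So \eqref{eq:ros} is at most $2K_2(4k2^{-5k/12})^pM$, which is at most $2^{-kp/3}M$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conc}]
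By Lemma \ref{lem:moment} with $h=R$,
\[ \mu_z(|\delta_z|>1/k)\le k^p2^{-kp(R-1)/3}=O(n^{-100}). \]
Fix $e$, $t$ and a possible tree $U$, including the indices of its clauses and the contents of their slots. The event $\{T_e=U\}$ says exactly that these clauses have these contents. Lemma \ref{lem:first} therefore gives
\[ \E\Big[2^{-n}\sum_{\sigma\in\Bad_{e,t}}w_t(\sigma)\ \Big|\ T_e=U\Big]\le N\,2^{-n}\sum_\sigma\one\{|\delta_z(\sigma)|>1/k\}\prod_{C_i\in U,\,i\le t}\varphi(b_i(\sigma)). \]
Since $U$ is a tree and $\varphi$ has conditional mean $1$, the weights $2^{-n}\prod\varphi$ on the right form a probability measure. Its marginal on $T_{e,t}$ differs from $\mu_z$ only by the factor $\lambda$ at $e$, so it is at most $2\mu_z$. The right side is thus $O(n^{-99})$. Sum over the $O(n^2)$ pairs $(e,t)$ and apply Markov's inequality.
\end{proof}

\section{From concentration to the Hardy inequality}\label{sec:hardy}

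We show that a function of small energy cannot bias an unpinned variable by much. This property passes from the leaves to the root of a branch.

\begin{defn*}
Let $\mu$ be a probability measure with Dirichlet form $\cE$. A function $\psi$ with values in $[0,1]$ is \emph{stiff} if $\mu(\psi)\in[\frac13,\frac23]$ and, for all $g$,
\[ \big(\mu(\psi g^2)-\mu(\psi)\mu(g^2)\big)^2\le25\,\mu(g^2)\,\cE(g). \]
\end{defn*}

\begin{lem}\label{lem:tensor}
There is an absolute constant $a\in(0,0.01]$ with the following property. Let $\mu=\bigotimes_i\mu_i$, with Dirichlet form $\cE$ the sum of those of the factors, and let $\psi_i$ be stiff for $\mu_i$.
\begin{enumerate}
\item For all $\tau\ge1$ and $g$,
\[ \mu\Big(g^2\prod_i\psi_i\Big)\le e^\tau\prod_i\mu_i(\psi_i)\cdot\mu(g^2)+\frac{125}\tau\cE(g). \]
\item If the $\psi_i$ are indicators and $A$ is an event determined by them with $\mu(A)\le a$, then for all $g$,
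\[ \big(\mu(\one_Ag^2)-\mu(A)\mu(g^2)\big)^2\le\mu(g^2)\,\cE(g). \]
\end{enumerate}
\end{lem}
\begin{proof}
Assume $\mu(g^2)=1$. Draw a point from $\nu=g^2\mu$ and then, conditionally independently, bits $X_i$ with means $\psi_i$. Let $D$ be the relative entropy of the law of $(X_i)$ with respect to independent bits of means $\mu_i(\psi_i)$.

Write $\mathrm{kl}$ for binary relative entropy. For $x\in[\frac13,\frac23]$ we have $\mathrm{kl}(x'\|x)\le5(x'-x)^2$. By the chain rule, Jensen's inequality and stiffness,
\[ D\le5\sum_i\E_\nu\big(\nu(\psi_i\mid\text{the other factors})-\mu_i(\psi_i)\big)^2\le125\,\cE(g). \]

Let an event for the bits have probability $\gamma'$ under this law and $\gamma$ under the reference law. The entropy inequality gives $\tau\gamma'\le D+\log(1+e^\tau\gamma)$. Applied to the event that all bits equal $1$, this proves part 1.

For part 2, use $\mathrm{kl}(\gamma'\|\gamma)\le D$ with $\gamma\le a$. If $\gamma'\le\sqrt a$, then
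\[ \mathrm{kl}(\gamma'\|\gamma)\ge\frac{(\gamma'-\gamma)^2}{2\max\{\gamma,\gamma'\}}\ge\frac{(\gamma'-\gamma)^2}{2\sqrt a}. \]
If $\gamma'>\sqrt a$, then $\mathrm{kl}(\gamma'\|\gamma)\ge\gamma'(\frac12\log\frac1a-1)$. For small $a$, both lower bounds are at least $125(\gamma'-\gamma)^2$.
\end{proof}

Fix an outcome of the pinning procedure. For an unpinned variable $u$, equip $\hat\mu_u$ with the Dirichlet form $\cE_u$ of the Glauber dynamics on its unrevealed variables. Let $\chi_u$ be the indicator that the parent literal of $u$ is false. Let $\psi_u$ be its conditional expectation under $\hat\mu_u$ given all variables except $u$.

\begin{lem}\label{lem:stiff}
For every unpinned $u$, both $\chi_u$ and $\psi_u$ are stiff for $\hat\mu_u$.
\end{lem}
\begin{proof}
Both functions have mean $x_u\in[\frac13,\frac23]$. We use induction from the bottom of the branch. Let $\hat\mu_u(g^2)=1$, $\nu=g^2\hat\mu_u$ and $E=\cE_u(g)$.

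For $s\in\{0,1\}$, let $\mathcal C_s$ be the set of clauses directly below $u$ that are satisfied by $\sigma_u=s$. Let $A_s$ be the event that, in some clause of $\mathcal C_s$, the literals of all the children are false. When $\sigma_u=s$, the variable $u$ is free exactly when $A_s$ fails.

Condition on $\sigma_u=s$ and on the subtrees under the clauses of $\mathcal C_{1-s}$. The subtrees of the unpinned children $u'$ in $\mathcal C_s$ are then independent with laws $\hat\mu_{u'}$. The event $A_s$ has conditional probability $\gamma_s=1-\prod_{C\in\mathcal C_s}(1-\pi_C)\le a$. Apply part 2 of Lemma \ref{lem:tensor}, and average over the conditioning using Cauchy--Schwarz. This gives
\begin{equation}\label{eq:free}
\big|\nu(\sigma_u=s,\ u\text{ free})-(1-\gamma_s)\nu(\sigma_u=s)\big|\le\sqrt E.
\end{equation}

Let $(r_0,r_1)$ be the conditional law of $u$ when it is free. If $g_0,g_1$ are the values of $g$ at the two ends of such a flip, then
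\[ r_0r_1|g_1^2-g_0^2|\le\big(r_0r_1(g_1-g_0)^2\big)^{1/2}\big(r_0g_0^2+r_1g_1^2\big)^{1/2}. \]
Averaging this and using Cauchy--Schwarz again,
\begin{equation}\label{eq:flip}
|\nu(\chi_u)-\nu(\psi_u)|=\big|r_0\,\nu(\sigma_u=1,\ u\text{ free})-r_1\,\nu(\sigma_u=0,\ u\text{ free})\big|\le\sqrt E.
\end{equation}
Combining \eqref{eq:free} and \eqref{eq:flip},
\[ \big|r_0(1-\gamma_1)\nu(\sigma_u=1)-r_1(1-\gamma_0)\nu(\sigma_u=0)\big|\le2\sqrt E. \]
The expression inside the absolute value is an affine function of $\nu(\sigma_u=1)$ with slope at least $1-a\ge\frac12$. It vanishes when $g=1$. Hence $|\nu(\chi_u)-x_u|\le4\sqrt E$, and then $|\nu(\psi_u)-x_u|\le5\sqrt E$ by \eqref{eq:flip}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:hardy}]
By the \emph{clauses of $v$} we mean the clauses of $\Phi$ containing $v$; for $v=y$ we mean $C_{t+1}$ alone. Call a slot of one of these clauses a \emph{child} if it is not occupied by $v$. Delete the clauses of $v$ from $\Phi$, and explore $R$ generations from the variable of each child. Call a child \emph{regular} if the explored subgraph is a tree, shares no variable with that of another child, and, in the case of $\cS_{t,\eta}$, does not contain $C_{t+1}$.

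The explored subgraphs and the clauses of $v$ lie in one ball of radius $R+2$, which has at most one cycle. So at most two children fail the first two conditions, and at most one more fails the third. Likewise $v$ occupies at most two slots of any clause, and lies in at most three exceptional clauses. For a regular child with occurrence $e$, the explored subgraph is the tree $T_e$.

Let $G_v$ be the event that $\Bad_{e,t}$ fails for every regular child $e$ in a clause of the system. Run the pinning procedure on the branches $T_{e,t}$ of these children. Condition $\mu^v$ on the outcomes and on all variables outside the unrevealed parts of these branches. This determines $G_v$, and we assume that $G_v$ holds. Each regular child $z$ is then unpinned and has $x_z\le\frac12(1+\frac2k)$. The unrevealed variables have law $\bigotimes_z\hat\mu_z$, conditioned on each clause of the system containing $v$ being satisfied for both values of $v$. Write $\langle h\rangle$ for the conditional expectation of $hg^2$.

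Fix a clause $C\ni v$ of the system. Split its regular children into sets $I$ and $J$, each of size at least $k/2-3$. Let $\cE_I$ and $\cE_J$ be the parts of the conditional Dirichlet form of $g$ that come from the corresponding branches, and let $\cE_C=\cE_I+\cE_J$. Put
\[ \chi_I=\prod_{z\in I}\chi_z,\qquad\psi_I=\prod_{z\in I}\psi_z. \]
Let $U_I$ be the indicator that the literals outside $I$ satisfy $C$ for both values of $v$. Define $\chi_J,\psi_J,U_J$ in the same way. On $\Omega^v$,
\[ \chi_I\le U_I,\qquad1\le U_J+\chi_I,\qquad1\le U_I+U_J. \]

Given everything outside the branches of $I$, and given $U_I=1$, these branches are independent with laws $\hat\mu_z$. Also $\prod_{z\in I}x_z\le64\cdot2^{-k/2}$. Set $\tau=750B$ and $\beta=64e^\tau2^{-k/2}$. Let $h\in[0,1]$ be any function that does not depend on the branches of $I$. Lemma \ref{lem:stiff} and part 1 of Lemma \ref{lem:tensor} give
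\[ \max\big\{\langle hU_I\chi_I\rangle,\ \langle hU_I\psi_I\rangle\big\}\le\beta\langle h\rangle+\frac{\cE_I}{6B}. \]
The same holds with $I$ and $J$ exchanged. Taking $k$ so large that $\beta\le1/24$, we obtain in turn
\begin{align*}
\langle\chi_I\rangle&\le\beta\langle1\rangle+\frac{\cE_I}{6B},\\
\langle\psi_J\rangle&\le\langle U_J\psi_J\rangle+\langle\chi_I\rangle\le2\beta\langle1\rangle+\frac{\cE_C}{6B},\\
\langle\psi_I\psi_J\rangle&\le\beta\langle\psi_J\rangle+\beta\langle\psi_I\rangle+\frac{\cE_C}{6B}\le4\beta^2\langle1\rangle+\frac{\cE_C}{2B}.
\end{align*}

If $C$ is ordinary, then $\psi_{z,C}=\psi_z$ for its regular children, so its term in $W_v$ is at most $B\psi_I\psi_J$. If $C$ is exceptional, its term is at most $\chi_I+\chi_J$. Summing over $C$,
\[ \langle W_v\rangle\le(8dB\beta^2+6\beta)\langle1\rangle+\tfrac12\sum_C\cE_C. \]
The first coefficient is at most $\frac12$ when $c$ is small. The forms $\cE_C$ involve disjoint sets of variables, so averaging over the conditioning completes the proof.
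\end{proof}

\section{The Bochner inequality}\label{sec:bochner}

Once the variables outside an ordinary clause are fixed, the remaining solutions form a cube with at most one point removed. The next lemma says that removing this point has an effect proportional to its probability, with no factor of the dimension.

Let $\rho$ be a product measure on $\{0,1\}^U$, where $\ell=|U|\ge2$ and $\alpha_v=\rho_v(1)\in[\frac13,\frac23]$. We also write $\rho$ for its marginals, and $e_v$ for the unit vectors. For a function $f$ on $\{0,1\}^U\setminus\{0\}$, the function $g_v=\partial_vf$ is defined on $\{0,1\}^{U\setminus v}\setminus\{0\}$. Put
\[ D_v=s_v\sum_{x\ne0}\rho(x)g_v(x)^2,\qquad H_v=s_v\sum_{u\ne v}s_u\sum_{x\ne0}\rho(x)\big(\partial_ug_v(x)\big)^2, \]
where $x$ ranges over $\{0,1\}^{U\setminus v}$ in the first sum and over $\{0,1\}^{U\setminus\{u,v\}}$ in the second. Let $\rho_0=\prod_{v\in U}(1-\alpha_v)$.

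\begin{lem}\label{lem:cube}
There is an absolute constant $B\ge1$ such that
\[ X:=\rho_0\sum_{u\ne v}\alpha_u\alpha_v\,g_u(e_v)\,g_v(e_u)\ \ge\ -B\rho_0\sum_vD_v-\tfrac12\sum_vH_v. \]
\end{lem}
\begin{proof}
In this proof all implied constants are absolute. We have $|X|\le\rho_0\sum_{u\ne v}g_v(e_u)^2=O(\sum_vD_v)$ and $\rho_0\ge3^{-\ell}$. So the claim holds for bounded $\ell$, and we may assume that $\ell$ is large.

Extend $g_v$ to the full cube $\{0,1\}^{U\setminus v}$ by letting $g_v(0)$ be the average of the values $g_v(e_u)$. Then
\[ \sum_u\big(g_v(e_u)-g_v(0)\big)^2\le\frac2{\ell-1}\sum_{u\ne u'}\big(g_v(e_u)-g_v(e_u+e_{u'})\big)^2. \]
Points with at most two ones have comparable probabilities. Hence the extension has Dirichlet form $O(H_v)$ and second moment $O(D_v)$. Let $\bar g_v$ be its mean, so that $\bar g_v^2=O(D_v)$, and let $h=g_v-\bar g_v$.

The Poincar\'e and log-Sobolev inequalities for product measures \cite{DSC} bound $\rho(h^2)$ and $\operatorname{Ent}(h^2)$ by $O(H_v)$. The set $A$ of unit vectors has probability at most $\ell(\frac23)^{\ell-1}\le e^{-\ell/4}$. By the entropy inequality,
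\[ \frac\ell4\,\rho(\one_Ah^2)\le\operatorname{Ent}(h^2)+\rho(h^2)\log2=O(H_v). \]
So the numbers $\epsilon_{vu}=g_v(e_u)-\bar g_v$ satisfy $\rho_0\sum_u\epsilon_{vu}^2\le K_3H_v/\ell$, with $K_3$ absolute. Now expand:
\begin{align*}
\frac X{\rho_0}&=\Big(\sum_v\alpha_v\bar g_v\Big)^2-\sum_v\alpha_v^2\bar g_v^2+2\sum_u\alpha_u\bar g_u\sum_{v\ne u}\alpha_v\epsilon_{vu}+\sum_{u\ne v}\alpha_u\alpha_v\epsilon_{uv}\epsilon_{vu}\\
&\ge-(1+4K_3)\sum_v\bar g_v^2-\Big(\frac\ell{4K_3}+1\Big)\sum_{u\ne v}\epsilon_{vu}^2.
\end{align*}
Here we dropped the square and used Cauchy--Schwarz on the last two sums. For $\ell\ge4K_3$ this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bochner}]
Write
\[ \|Lf\|^2=\sum_v\|Q_vf\|^2+\sum_{u\ne v}\langle Q_uf,Q_vf\rangle. \]
The first sum is $\sum_v\kappa_v\mu^v((\partial_vf)^2)$. Split each term of the second sum over the squares obtained by fixing all variables except $u$ and $v$. Only points at which both $u$ and $v$ are free contribute.

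A square with four solutions, given by an assignment $x$ of the other variables, contributes $s_us_v\rho(x)(\partial_u\partial_vf)^2/\rho(\Omega)$. The total from these squares is $\sum_v\kappa_v\cE^v(\partial_vf)$. A square with at most two solutions contributes nothing. A square with three solutions contributes $\mu(\sigma)Q_uf(\sigma)Q_vf(\sigma)$, where $\sigma$ is the corner opposite the missing one. The missing corner violates some clause $C$, and $u$ and $v$ are then exactly the variables that satisfy $C$ in $\sigma$. We assign the square to one such clause. If $C$ is ordinary, it is the only clause containing both $u$ and $v$.

Let $C$ be exceptional. For each square assigned to $C$, use
\[ Q_uf\,Q_vf\ge-\tfrac12(Q_uf)^2-\tfrac12(Q_vf)^2. \]
For given $\sigma$ and $v$, at most one $u$ occurs, and it is the only variable other than $v$ that satisfies $C$. Summing over ordered pairs, the loss is covered by the terms of $C$ in the functions $W_v$.

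Let $C$ be ordinary, and fix the variables outside $C$. Every other clause contains at most one variable of $C$, so the other clauses constrain these variables separately. Let $U$ be the set of variables of $C$ that they leave unconstrained; the rest have forced values. No square is assigned to $C$ unless $|U|\ge2$ and all forced literals are false. In that case, take the truth values of the literals as coordinates. The solutions then form $\{0,1\}^U\setminus\{0\}$, and the squares assigned to $C$ have middle corners $e_u+e_v$.

Up to the weight of the fixed variables, these squares contribute exactly the quantity $X$ of Lemma \ref{lem:cube}. Moreover $\rho_0\le\prod_{z\in C\setminus v}\psi_{z,C}$ for $v\in U$. Apply the lemma, and sum over the fixed variables and over $C$. The terms $B\rho_0D_v$ are covered by the ordinary part of $W_v$. Each pair of variables lies in at most one ordinary clause, so the terms $\frac12H_v$ add up to at most $\frac12\sum_v\kappa_v\cE^v(\partial_vf)$.
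\end{proof}

\section{Proof of Theorem \ref{thm:iso}}\label{sec:iso}

We pass from $w_t$ to $w_{t+1}$ in small steps, through
\[ w_t,\ w_{t,1},\ w_{t,1/2},\ w_{t,1/4},\ \dots,\ w_{t,\eta_*},\ w_{t+1}, \]
where $\eta_*$ is the first power of $\frac12$ below $n^{-100}$. Concatenating these lists gives weights $\omega_0=w_0,\omega_1,\dots,\omega_{j_*}=w_m$ with $j_*=O(n\log n)$. Let $\nu_j$ be $\omega_j$ normalized, and write $\partial_j=\partial_{\nu_j}$. Put $\theta=n^{-44}$ and $\zeta=n^{-43}$.

\begin{defn*}
A set $S$ is \emph{$j$-tight} if $\partial_jS\le\theta$. The measure $\nu_j$ is \emph{smoothable} if for every $S$ there is a $j$-tight $S'$ with $\nu_j(S\triangle S')\le K\log n\cdot\partial_jS$, where $K=1800$. The step from $j$ to $j+1$ is \emph{gentle} if $\nu_{j+1}\le32\nu_j$ everywhere, and $\nu_j\le32\nu_{j+1}$ outside a set of $\nu_j$-measure at most $n^{-90}$.
\end{defn*}

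\begin{lem}\label{lem:smooth}
W.h.p.\ every $\nu_j$ is smoothable and every step is gentle.
\end{lem}
\begin{proof}
The ratio of consecutive weights lies in $[\frac14,4]$, except in the step from $w_{t,\eta_*}$ to $w_{t+1}$, where it vanishes on the assignments violating $C_{t+1}$. By \eqref{eq:soft} and Lemma \ref{lem:whp}, these have measure at most $2\eta_*Z_t/Z_{t+1}\le2n^{-93}$. So all steps are gentle.

Fix $j$ and $S$. Regard $f=\one_S$ as a function on the corresponding system, not depending on $y$. In $\cE$, an edge whose ends have measures $m_1$ and $m_2$ has conductance $m_1m_2/(m_1+m_2)$. This lies between $\frac12\min\{m_1,m_2\}$ and $\min\{m_1,m_2\}$. In particular $\cE(f)\le\partial_jS\le n$.

Let $T=100\log n$ and $F=e^{-TL}f$. Corollary \ref{cor:decay} gives $\cE(F)\le3n^{-90}$, and the inequality $(1-e^{-x})^2\le x$ gives $\|F-f\|^2\le T\cE(f)$.

For the system $\cS_t$, put $F'=F$. For $\cS_{t,\eta}$, put $F'(\sigma)=F(\sigma,y(\sigma))$, where $y(\sigma)=0$ if $\sigma$ satisfies $C_{t+1}$ and $y(\sigma)=1$ otherwise. The point $(\sigma,y(\sigma))$ has measure at least $\nu_j(\sigma)/2$, so
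\[ \nu_j\big((F'-f)^2\big)\le2T\,\partial_jS. \]

Consider neighbors $\sigma,\sigma'$ in the support of $\nu_j$. If $y(\sigma)=y(\sigma')$, the corresponding edge of the system has conductance at least $\frac14\min\{\nu_j(\sigma),\nu_j(\sigma')\}$. If $y(\sigma)=1$ and $y(\sigma')=0$, use the path $(\sigma,1),(\sigma',1),(\sigma',0)$. Both of its edges have conductance at least $\nu_j(\sigma)/4$. No edge is used twice, since $\sigma'$ has at most one neighbor violating $C_{t+1}$. For both kinds of system we conclude that
\[ \sum_{\{\sigma,\sigma'\}}\min\{\nu_j(\sigma),\nu_j(\sigma')\}\big(F'(\sigma)-F'(\sigma')\big)^2\le8\cE(F). \]
By the co-area formula and Cauchy--Schwarz,
\begin{equation}\label{eq:coarea}
\int_0^1\partial_j\{F'>s\}\,ds\le\big(4n\,\cE(F)\big)^{1/2}=O(n^{-44.5}).
\end{equation}
So $S'=\{F'>s\}$ is $j$-tight for some $s\in[\frac13,\frac23]$. It satisfies $\nu_j(S\triangle S')\le9\nu_j((F'-f)^2)\le18T\,\partial_jS$.
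\end{proof}

Call a set $M$ \emph{$j$-coherent} if $\min\{\nu_j(M\cap S),\nu_j(M\setminus S)\}\le\zeta$ for every $j$-tight $S$. The next lemma carries a coherent set through one step. The parameters $\theta$ and $\zeta$ do not deteriorate, so the losses from different steps only add.

\begin{lem}\label{lem:step}
Suppose that $\nu_j$ and $\nu_{j+1}$ are smoothable and that the step between them is gentle. If $M$ is $j$-coherent, there is a $(j+1)$-coherent set $M'$ with $\nu_{j+1}(M\setminus M')\le320\zeta$.
\end{lem}
\begin{proof}
Write $\nu=\nu_{j+1}$ and $\zeta'=64\zeta$, and say ``tight'' for $(j+1)$-tight. A tight set $S$ has $\partial_jS\le32\theta+n^{-89}$, so it differs from a $j$-tight set by $\nu_j$-measure at most $\zeta$. Coherence of $M$ and the bound $\nu\le32\nu_j$ give
\begin{equation}\label{eq:dich}
\min\{\nu(M\cap S),\nu(M\setminus S)\}\le\zeta'.
\end{equation}

If $\nu(M)\le5\zeta'$, take $M'=\varnothing$. Otherwise, call a tight set $S$ \emph{large} if $\nu(M\setminus S)\le\zeta'$. The whole cube is large. Let $M'$ be a large set of minimum $\nu$-measure.

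To see that $M'$ is coherent, let $S$ be tight. The sets $M'\cap S$ and $M'\setminus S$ have boundary at most $2\theta$. So they differ by $\nu$-measure at most $\zeta$ from tight sets $S_1$ and $S_2$ respectively. If neither $S_1$ nor $S_2$ were large, \eqref{eq:dich} would give $\nu(M)\le\zeta'+2(\zeta'+\zeta)\le5\zeta'$, a contradiction.

If $S_1$ is large, minimality gives $\nu(M')\le\nu(S_1)\le\nu(M'\cap S)+\zeta$, that is, $\nu(M'\setminus S)\le\zeta$. If $S_2$ is large, we get $\nu(M'\cap S)\le\zeta$ in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
The measure $\nu_0$ is uniform, so $M_0=\{0,1\}^n$ is $0$-coherent by the Poincar\'e inequality on the cube. Define $M_1,M_2,\dots$ by Lemma \ref{lem:step}, breaking ties by a fixed rule, for as long as the measures are defined and the hypotheses of that lemma hold. Let $A_j=M_{j-1}\setminus M_j$ if $M_j$ is defined, and $A_j=\varnothing$ otherwise.

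Suppose that $\omega_j$ is $w_{t+1}$ or one of the weights $w_{t,\eta}$. Then $A_j$ is determined by $C_1,\dots,C_{t+1}$, and $\frac12w_{t+1}\le\omega_j\le2w_t$. By Lemma \ref{lem:first},
\[ \E\Big[2^{-n}\sum_{\sigma\in A_j}w_m(\sigma)\ \Big|\ C_1,\dots,C_{t+1}\Big]\le N2^{-n}\sum_{\sigma\in A_j}w_{t+1}(\sigma)\le4N\cdot320\zeta\,Z_t. \]
Since $\E Z_t\le N$, the expected sum of these quantities over $j$ is $O(n^{-40}\log n)$. Hence w.h.p.
\[ \sum_j2^{-n}\sum_{\sigma\in A_j}w_m(\sigma)\le n^{-39}. \]

By Lemmas \ref{lem:whp} and \ref{lem:smooth}, w.h.p.\ we also have that $Z_m\ge1/n$ and that the construction reaches $j_*$. The complement of $M_{j_*}$ is contained in $\bigcup_jA_j$, so it has $\mu_\Phi$-measure at most $n^{-38}$. By coherence, every $j_*$-tight set $S'$ then satisfies $\min\{\mu_\Phi(S'),1-\mu_\Phi(S')\}\le\zeta+n^{-38}$. The theorem follows because $\nu_{j_*}=\mu_\Phi$ is smoothable.
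\end{proof}

\section{Mixing of the Glauber dynamics}\label{sec:mix}

In this section $\mu=\mu_\Phi$, $\cE=\cE_\Phi$ and $\partial=\partial_\mu$. We assume that the conclusions of Corollary \ref{cor:decay} and Theorem \ref{thm:iso} hold.

\begin{proof}[Proof of Theorem \ref{thm:wpi}]
Let $T=100\log n$ and $F=e^{-TL}f$, so that $\cE(F)\le3n^{-90}$. Theorem \ref{thm:iso} and the argument for \eqref{eq:coarea} give
\[ \Var(F)\le2\int_0^1\mu(F>s)\,\mu(F\le s)\,ds\le O(n^{-44.5}\log n)+4n^{-38}. \]
By Corollary \ref{cor:decay},
\[ \Var(f)-\Var(F)=2\int_0^T\cE(e^{-sL}f)\,ds\le2\cE(f)+4Tn^{-90}. \]
Adding the two bounds proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with part 2. Since $P=I-L/n$ and $0\le L\le n$, Theorem \ref{thm:wpi} gives, for $f$ with values in $[0,1]$,
\[ \Var(Pf)\le\Var(f)-\frac{\cE(f)}n\le\Big(1-\frac1{2n}\Big)\Var(f)+\frac{n^{-30}}{2n}. \]
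Hence $\Var(P^tf)\le e^{-t/2n}+n^{-30}$. Apply this to $f=n^{-10}\,d\nu/d\mu$. For $t\ge60n\log n$, the density of $\nu P^t$ has variance at most $2n^{-10}$, which proves part 2.

For part 1 we use the standard device of discarding a small set to obtain a conductance bound. Since $\cE(\one_S)=\frac12\partial S$, Theorem \ref{thm:wpi} gives
\[ \mu(S)(1-\mu(S))\le\partial S+n^{-30}. \]
So every set of solutions $S$ with $\mu(S)\le\frac34$ and $\partial S\le\mu(S)/8$ has $\mu(S)\le8n^{-30}$. Let $A$ be such a set of maximum measure, possibly empty, and let $G$ be the set of the remaining solutions.

Let $S\subset G$ be nonempty with $\mu(S)\le\frac12$. By maximality, $\partial(S\cup A)>(\mu(S)+\mu(A))/8$. Since $\partial A\le\mu(A)/8$, the edges from $S$ to $G\setminus S$ contribute more than $\mu(S)/8$ to $\partial S$.

Consider the chain on $G$ that rejects moves into $A$. It is lazy, and makes each allowed flip with probability $1/2n$. So its conductance is at least $1/16n$, and Cheeger's inequality \cite{LP} bounds its spectral gap below by $1/512n^2$. After $t_0=512n^3$ steps from any point of $G$, its law is within $2^ne^{-n}$ of $\mu(\cdot\mid G)$ in total variation.

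The two chains can be coupled to agree until the original one enters $A$. Started from $\mu$, the original chain visits $A$ by time $t_0$ with probability at most $(t_0+1)\mu(A)=O(n^{-27})$. By Markov's inequality, this probability is $O(n^{-17})$ from all but an $n^{-10}$ fraction of the initial solutions. For these solutions,
\[ d_{\mathrm{TV}}(P^{t_0}(\sigma,\cdot),\mu)\le O(n^{-17})+(2/e)^n+\mu(A)\le n^{-10}. \]
The distance to $\mu$ is nonincreasing in time, so the bound holds for all $t\ge t_0$.
\end{proof}

\end{document}
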